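\documentclass[11pt,leqno,oneside]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LO}{\mathcal{I}_{LO}}

\title[Order-detection, flows, and cables]{Order-detection, pseudo-Anosov flows, and applications to fibered knots and their cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

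\begin{document}

\begin{abstract}
We prove that every Dehn surgery with slope in $(-1,1)$ on a nontrivial fibered knot in $S^3$ has left-orderable fundamental group. The trefoils show that this interval cannot be enlarged. For a hyperbolic fibered knot of genus $g$ whose fractional Dehn twist coefficient lies in $(0,1/2g]$, we obtain every slope less than $2g-1$. In particular, every non-L-space surgery on a hyperbolic knot with a lens space surgery has left-orderable fundamental group. For the corresponding cables we remove the detection hypothesis from the cabling theorem of Clay and Lu, and strengthen its conclusion to strong detection. These results follow from a homological criterion for left-orderability of a $3$-manifold carrying a pseudo-Anosov flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the L-space conjecture, three conditions on an irreducible rational homology $3$-sphere should coincide: its fundamental group is left-orderable, it carries a co-orientable taut foliation, and it is not an L-space \cite{BGW13,Juh15}. Surgery on a nontrivial knot $K\subset S^3$ of genus $g$ is a basic test. No surgery with slope in $(1-2g,2g-1)$ is an L-space, and if $K$ has a positive L-space surgery then the non-L-space slopes are exactly those less than $2g-1$ \cite{OS11}. All of these slopes should therefore belong to
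\[\LO(K)=\{r\in\QQ : \pi_1(S^3_r(K))\text{ is left-orderable}\}.\]

Order-detection of slopes \cite{BC17,BC24} is the relative form of this question. Detected slopes govern gluing along tori, and strongly detected slopes govern Dehn filling. Clay and Lu \cite{CL} studied how these slopes behave under cabling. If $K'$ is the $(p,q)$-cable of $K$ and $p/q<2g-1$, they show that every slope for $K'$ is order-detected \emph{provided} that every slope in $[-\infty,2g-1]$ is order-detected for $K$ \cite[Theorem 1.3(2)]{CL}. This hypothesis has been checked only for special families. The general input available to them, due to Boyer, Gordon and Hu \cite[Corollary 1.4]{BGHa}, is a countable set of detected slopes accumulating only at $0$. They also note the absence of general results on strong detection \cite[Remark 8.12]{CL}.

Here we produce explicit intervals of strongly detected slopes.

\begin{theorem}\label{thm:fibered}
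If $K\subset S^3$ is a nontrivial fibered knot, then $(-1,1)\cap\QQ\subset\LO(K)$. Consequently every rational slope in $(-1,1)$ is strongly order-detected, and every slope in $[-1,1]$ is order-detected.
\end{theorem}

Both endpoints are sharp, since the Poincar\'e sphere is $+1$-surgery on one trefoil and $-1$-surgery on the other. For hyperbolic knots we can say more in terms of the fractional Dehn twist coefficient $c(K)$ of the monodromy. After passing to the mirror image if necessary, $c(K)$ is either $0$ or $1/a$ for an integer $a\geq2$.

\begin{theorem}\label{thm:hyperbolic}
Let $K\subset S^3$ be a hyperbolic fibered knot of genus $g$, and let $r\in\QQ$. Then $r\in\LO(K)$ in each of the following cases.
\begin{enumerate}
\item $c(K)=0$ and $|r|<\min\{d,2g-1\}$, where $d\geq 1$ is the number of prongs of the monodromy at the puncture.
\item $c(K)=1/a>0$ and $r<a/2$.
\item $c(K)=1/a$ with $a\geq 2g$, and $r<2g-1$.
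\item $c(K)=1/a$ with $0<a\leq 2g-2$, and $r>2g-1$.
\end{enumerate}
\end{theorem}

For an L-space knot, (3) is the entire range predicted by the conjecture.

\begin{corollary}\label{cor:lens}
Let $K\subset S^3$ be a hyperbolic knot of genus $g$ with a positive lens space surgery. Then $c(K)=1/a$ with $a\geq2g$. Hence every surgery on $K$ that is not an L-space has left-orderable fundamental group.
\end{corollary}

The resulting cabling theorem assumes nothing about orderings.

\begin{theorem}\label{thm:cables}
Let $K'$ be the $(p,q)$-cable of a nontrivial fibered knot $K$ of genus $g$, where $q\geq2$ is the winding number. Suppose that $|p/q|<1$, or that $K$ is hyperbolic with $c(K)=1/a>0$ and one of the following holds:
\begin{enumerate}
\item $p/q<\lfloor a/2\rfloor$;
\item $a\geq 2g$ and $p/q<2g-1$;
\item $a\leq 2g-2$ and $p/q>2g-1$.
\end{enumerate}
Then every slope for $K'$ is order-detected, every non-meridional rational slope is strongly order-detected, and $\LO(K')=\QQ\setminus\{pq\}$.
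\end{theorem}

All of these statements come from one criterion. Let $\Phi$ be a pseudo-Anosov flow on a closed oriented $3$-manifold $Y$, and let $N$ be the complement of the singular orbits. Let $\omega\in H^1(N;\ZZ/2)$ be the obstruction to co-orienting the weak stable foliation. For a singular orbit $\gamma$, write $k_\gamma$ for its number of prongs and $m_\gamma$ for its meridian. Write $d_\gamma$ for one of the curves in which the local stable leaf of $\gamma$ meets the boundary of a tubular neighbourhood of $\gamma$.

\begin{theorem}\label{thm:criterion}
Suppose that $\psi\in H^1(N;\ZZ)$ reduces to $\omega$ modulo $2$, and that for each singular orbit $\gamma$,
\begin{enumerate}
\item $|\psi(m_\gamma)|\leq k_\gamma-2$, and
\item if this inequality is strict, then $\psi(d_\gamma)\neq0$.
\end{enumerate}
Then $\pi_1(Y)$ is left-orderable.
\end{theorem}

Theorem \ref{thm:fibered} is the orderability counterpart of Roberts' taut foliations \cite{Rob01}. Earlier intervals in $\LO(K)$ required additional structure. Culler and Dunfield \cite{CuD18} and Herald and Zhang \cite{HZ19} found intervals around $0$, of unspecified length, when the Alexander polynomial has a simple root on the unit circle. Zung \cite{Zun24} and Zhao \cite{Zha26} treated pseudo-Anosov monodromies whose invariant foliations are co-orientable, with the co-orientation respectively preserved and reversed. Zhao's work is closest to ours. It gives Theorem \ref{thm:hyperbolic}(2) in the co-orientable case, and all non-L-space surgeries on the $(-2,3,2n+1)$-pretzel knots. Theorem \ref{thm:hyperbolic} needs no co-orientability, and part (3) is new even in that case. For example, the L-space knot $o9_{19364}$ has $g=14$ and $a=48$. The slopes in $(24,27)$ are left open in \cite{Zha26}, and (3) covers them.

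The proof of Theorem \ref{thm:criterion} builds on the action of $\pi_1(Y)$ on the ideal circle of the orbit space \cite{CD03,Fen12}. Such an action lifts to the line when its Euler class vanishes, but for Dehn fillings this is a restrictive condition \cite{Hu23}. The idea of changing the action by cyclically reordering the sectors at a singular leaf is the \emph{flipping} of Calegari and Dunfield \cite{CD03}. It was developed into \emph{recalibration} by Boyer, Gordon and Hu \cite{BGHc}, who also proposed it as a tool for order-detection. A cyclic ordering of $k$ sectors that is invariant under a $k$-cycle must have rotation number $j/k$ with $j$ coprime to $k$, and this prevents one from obtaining every slope of an interval. Our contribution is to allow every $0<j<k$. We work directly on the line and require only \emph{adjacent} sectors to alternate. This suffices because a compact path meets two prongs of only finitely many singular leaves.

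We do not obtain the full interval $(1-2g,2g-1)$ for every knot. For non-fibered knots we prove only a conditional statement: the slopes in $(-1/2,1/2)$ belong to $\LO(K)$, granted the flows announced by Gabai and Mosher (Theorem \ref{thm:general}). None of the results stated above depends on those flows.

\subsection{Organisation of the paper}
Section \ref{sec:defs} collects the facts we need about detection and flows. Theorem \ref{thm:criterion} is proved in Section \ref{sec:gluing}. In Section \ref{sec:knots} we compute the slopes that it provides, proving Theorems \ref{thm:fibered} and \ref{thm:hyperbolic} and Corollary \ref{cor:lens}. Section \ref{sec:cables} treats cables, and ends with non-fibered knots and the cases left open.

\section{Definitions}\label{sec:defs}

\subsection{Order-detection}
By convention the trivial group is not left-orderable. A \emph{knot manifold} is a compact, connected, orientable, irreducible $3$-manifold $M$ whose boundary is an incompressible torus. A left-ordering of $\pi_1(M)$ determines a slope on $\partial M$, namely the line separating the positive and negative elements of $\pi_1(\partial M)$. A slope is \emph{order-detected} if it is determined by some left-ordering and by all conjugates of that ordering. A rational slope $\alpha$ is \emph{strongly order-detected} exactly when the group of the Dehn filling $M(\alpha)$ has a left-orderable quotient \cite[Theorem 1.9]{BC24}. We use the following results.

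\begin{enumerate}
\item[D1.] If $Y$ is closed, orientable and irreducible, and $\pi_1(Y)$ has a nontrivial homomorphism to a left-orderable group, then $\pi_1(Y)$ is left-orderable \cite[Theorem 1.1]{BRW05}. In particular, a nontrivial order-preserving action on a totally ordered set suffices.
\item[D2.] The order-detected slopes form a closed set, which contains the strongly order-detected slopes and the rational longitude \cite{BC24}.
\item[D3.] If two knot manifolds are glued by a map that matches an order-detected slope of one with an order-detected slope of the other, then the union has left-orderable fundamental group \cite[Theorem 1.3]{BC24}.
\end{enumerate}

For a knot $K\subset S^3$ with meridian $\mu$ and longitude $\lambda$, we identify the slope of $x\mu+y\lambda$ with $x/y$. We write $\Delta$ for the absolute value of the intersection number. If $K$ is nontrivial then $S^3_0(K)$ is irreducible \cite{Gab87}, so $0\in\LO(K)$ by D1. The manifold $S^3_r(K)$ is also irreducible whenever $r\notin\ZZ$ \cite{GL87}.

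\subsection{Orbit spaces}
Our pseudo-Anosov flows are topological, and include Anosov flows. If $\Phi$ is such a flow on a closed oriented $3$-manifold $Y$, then $Y$ is irreducible and aspherical. The orbit space $\OO$ of the lifted flow is a plane, over which $\widetilde Y$ is an $\RR$-bundle. The group $\Gamma=\pi_1(Y)$ acts on $\OO$, preserving its orientation and the singular foliation $\FF$ induced by the weak stable foliation. This foliation has the following standard properties; see \cite[Section 4]{FM01} and \cite{Fen12}.

\begin{enumerate}
\item[F1.] The singular points form a closed discrete set $\VV$, and no leaf contains two of them. Leaf stabilisers are cyclic. The stabiliser $\Gamma_v$ of $v\in\VV$ is generated by the corresponding singular orbit.
\item[F2.] Leaves are properly embedded. A regular leaf is a line. The leaf through $v\in\VV$ consists of $v$ and $k_v\geq3$ open rays, its \emph{prongs}.
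\item[F3.] A leaf meets a transversal at most once. Here a transversal is an arc in $\OO\setminus\VV$ transverse to $\FF$.
\end{enumerate}

\subsection{Degeneracy loci}\label{subsec:degeneracy}
As in \cite[Section 2.1]{BGHc}, a pseudo-Anosov flow on the complement of a knot $K$ is required to be modelled near $K$ on the suspension of a pseudo-Anosov map near a puncture. The stable prongs at the puncture meet the peripheral torus in parallel curves. Their union, coherently oriented, is the \emph{degeneracy locus} $\delta$. If $\alpha$ is a primitive peripheral class with $\Delta(\alpha,\delta)\geq2$, then Fried's construction extends the flow to a pseudo-Anosov flow on the $\alpha$-filling. The core becomes an orbit with $\Delta(\alpha,\delta)$ prongs \cite{Fri83}; see \cite[Section 3.1]{BGHc}. Since $S^3$ carries no pseudo-Anosov flow, for $K\subset S^3$ we have, up to sign,
\[\delta=d\mu\quad(d\geq1)\qquad\text{or}\qquad\delta=a\mu+\lambda\quad(a\in\ZZ).\]

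When $K$ is hyperbolic and fibered we use the suspension flow. The monodromy then has $\Delta(\lambda,\delta)$ prongs at the puncture. In the first case $c(K)=0$. In the second $c(K)=1/a$, and $|a|\geq2$ \cite[Theorem 8.8]{Gab97}, \cite{KR13}.

\section{Gluing orderings over the orbit space}\label{sec:gluing}

Fix $Y$, $\Phi$ and $\psi$ as in Theorem \ref{thm:criterion}, and set $\OO^\circ=\OO\setminus\VV$. We will construct a totally ordered $\Gamma$-set. It may help to picture a traveller who crosses every leaf of $\FF$ back and forth infinitely often. The elements of our set are the crossings, and we must decide the order in which they occur.

\subsection{Faces and crossing bundles}
For $v\in\VV$, label the prongs $P_i$, $i\in\ZZ/k_v$, counterclockwise. Let $A_i$ be the component of the complement of the leaf that lies between $P_i$ and $P_{i+1}$. We call $A_i$ a \emph{sector}, and its frontier $f_i=P_i\cup\{v\}\cup P_{i+1}$ a \emph{face} at $v$. The \emph{outer} side of $f_i$ is $A_i$, and the other side is \emph{inner}. A \emph{line} is a face or a regular leaf. Given two distinct lines, each lies on a definite side of the other. In particular, distinct faces at $v$ lie on each other's inner sides.

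Disjoint proper rays in an oriented plane are cyclically ordered, so the ends of the leaves of $\FF$ are cyclically ordered. Replace the end of each prong $P_i$ by two consecutive points, the first belonging to $f_{i-1}$ and the second to $f_i$. This gives a cyclically ordered $\Gamma$-set $\CC$ in which each point is an end of exactly one line. The two ends of a line cut $\CC$ into two intervals, consisting of the ends of the lines on its two sides. Let $\widetilde\CC$ be the totally ordered universal cover of $\CC$.

\begin{definition}
A \emph{crossing bundle} is a principal $\ZZ$-bundle over $\OO^\circ$, with action written $s\mapsto s+n$, together with a continuous choice for each element $s$ of a co-orientation of $\FF$ at its basepoint. We say that $s$ \emph{points} to this side, and require that $s$ and $s+1$ point to opposite sides. Fibres are ordered by $s<s+1$, and $z$ denotes the map $s\mapsto s+2$.
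\end{definition}

We need two crossing bundles. For the first, take the principal $\ZZ$-bundle over $N$ with monodromy $\psi$. Since $\psi$ reduces to $\omega$, its quotient by $2\ZZ$ may be identified with the double cover of co-orientations. Pull this bundle back to the preimage of $N$ in $\widetilde Y$, which is an $\RR$-bundle over $\OO^\circ$. It descends to a crossing bundle $\Sigma$ on which $\Gamma$ acts by automorphisms.

The second, $\Sigma^0$, comes from $\CC$. For a line $\ell$, let $\Sigma^0_\ell\subset\widetilde\CC$ be the set of lifts of its two ends, and write $s+1$ for the successor of $s$ in this set. Say that $s$ points to the side of $\ell$ whose interval lifts to $(s,s+1)$. Consider a foliation box in $\OO^\circ$, with either co-orientation. By F3, the positive sides of the lines passing through the box are nested; here a plaque on a prong contributes two lines. For any two such lines $\ell,\ell'$ there is therefore a unique side-preserving isomorphism $\Sigma^0_\ell\to\Sigma^0_{\ell'}$, $s\mapsto s'$, for which $(s,s+1)$ and $(s',s'+1)$ are nested. These isomorphisms are compatible with composition, so they define a crossing bundle $\Sigma^0$.

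For a face $f=f_i$, we call $P_i$ the \emph{base prong} of $f$, and write $\Sigma_f$ for the set of sections of $\Sigma$ over it. The same convention applies to other bundles, and agrees with the notation $\Sigma^0_f$. An element of $\Sigma_f$ is \emph{outward} if it points to the outer side of $f$, and \emph{inward} otherwise.

Transport along a small counterclockwise arc around $v$, from $P_i$ to $P_{i+1}$, gives a map $T:\Sigma_{f_i}\to\Sigma_{f_{i+1}}$ that exchanges outward and inward elements. Thus
\[\sigma(s)=T(s+1)\]
is a bijection from the outward elements of $\Sigma_{f_i}$ to those of $\Sigma_{f_{i+1}}$. Define $\sigma$ in the same way for $\Sigma^0$. There $T$ is given by nesting of intervals, as one sees by following a regular leaf in $A_i$ close to $v$. So for outward $s\in\Sigma^0_{f_i}$ we have, in $\widetilde\CC$,
\begin{equation}\label{eq:alternate}
s<s+1<\sigma(s)<\sigma(s)+1<s+2.
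\end{equation}

\begin{definition}
For a set $X$ of faces, put $\Sigma_X=\bigsqcup_{f\in X}\Sigma_f$. A total ordering of $\Sigma_X$ is \emph{coherent} if it extends the ordering of each $\Sigma_f$, and if for distinct $f,f'\in X$ every element of $\Sigma_{f'}$ lies between $s$ and $s+1$ for some $s\in\Sigma_f$ pointing towards $f'$.
\end{definition}

For example, the ordering that $\Sigma^0_X$ inherits from $\widetilde\CC$ is coherent. Our goal is a $\Gamma$-invariant coherent ordering of $\Sigma_X$ when $X$ is the set of all faces.

\subsection{Flat sets of faces}
For $v\in\VV$, define $i_v:\OO\setminus\{v\}\to\ZZ/k_v$ to be $i$ on $P_i\cup A_i$. For a face $f$, let $i_v(f)$ be the value of $i_v$ on the base prong of $f$. So $i_v(f)=i$ exactly when $f$ equals $f_i$ or lies on the outer side of $f_i$. In the universal cover of $\OO\setminus\{v\}$, number the lifts of the sets $P_i\cup A_i$ consecutively by $\ZZ$. For a path $\eta$ in $\OO^\circ$, let $n_v(\eta)$ be the change of this number along a lift of $\eta$. If $\eta$ is a loop, then $n_v(\eta)$ is $k_v$ times its winding number about $v$.

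\begin{lemma}\label{lem:finite}
For each path $\eta$ in $\OO^\circ$, we have $|n_v(\eta)|\leq1$ for all but finitely many $v\in\VV$.
\end{lemma}

\begin{proof}
If $|n_v(\eta)|\geq2$, then $\eta$ meets two distinct prongs at $v$. Covering $\eta$ by finitely many foliation boxes gives finitely many transversals such that every prong meeting $\eta$ meets one of them. So it suffices to show, for transversals $I$ and $J$, that at most two singular points have one prong meeting $I$ and a different prong meeting $J$.

Suppose there are three, $v_1,v_2,v_3$, whose leaves meet $I$ in this order. Let $P$ and $P'$ be the prongs at $v_2$ that meet $I$ and $J$ respectively. By F3, the leaves through $v_1$ and $v_3$ lie in the two sectors adjacent to $P$, one in each. Also by F3, the only sectors at $v_2$ that $J$ can meet are the two adjacent to $P'$. Since $J$ meets the leaves through $v_1$ and $v_3$, the prongs $P$ and $P'$ are adjacent to the same two sectors. As $k_{v_2}\geq3$ this gives $P=P'$, a contradiction.
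\end{proof}

\begin{definition}
A subset of $\ZZ/k$ is \emph{short} if it is contained in $\{i,i+1\}$ for some $i$. A set $X$ of faces is \emph{flat} if $i_v(X)$ is short for every $v\in\VV$.
\end{definition}

\begin{lemma}\label{lem:standard}
For each flat set $X$ there is a coherent ordering of $\Sigma_X$, called the \emph{standard ordering}, with the following properties.
\begin{enumerate}
\item It restricts to the standard ordering of $\Sigma_{X'}$ for each $X'\subset X$.
\item Each $g\in\Gamma$ carries it to the standard ordering of $\Sigma_{gX}$.
\item If $X=\{f_i,f_{i+1}\}$ consists of adjacent faces at a singular point, then it is given by \eqref{eq:alternate}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\to\OO^\circ$ be the bundle of side-preserving, order-preserving bijections $\Sigma^0_x\to\Sigma_x$. It is a principal $\langle z\rangle$-bundle. Write $z^{b_v}$ for its counterclockwise monodromy about $v$, and $T_\eta$ for transport along a path $\eta$. If $\eta$ is a loop, then $T_\eta=z^{e}$ where $e=\sum_v b_vn_v(\eta)/k_v$.

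Let $\{f,f'\}$ be flat. For each $v$ there is a unique $\epsilon_v(f,f')\in\{-1,0,1\}$ congruent to $i_v(f')-i_v(f)$ modulo $k_v$. Choose a path $\eta$ in $\OO^\circ$ from the base prong of $f$ to that of $f'$. Define $T_{f,f'}:B_f\to B_{f'}$ by
\[T_{f,f'}=z^{-e}\,T_\eta,\qquad e=\sum_{v\in\VV}b_v\,\frac{n_v(\eta)-\epsilon_v(f,f')}{k_v}.\]
Each term of the sum is an integer, and it vanishes when $|n_v(\eta)|\leq1$. So the sum is finite by Lemma \ref{lem:finite}. The formula for loops shows that $T_{f,f'}$ is independent of $\eta$. If $\{f,f',f''\}$ is flat, then $\epsilon_v(f,f')+\epsilon_v(f',f'')=\epsilon_v(f,f'')$ for every $v$, and hence $T_{f',f''}T_{f,f'}=T_{f,f''}$.

For a flat set $X$ we may therefore choose elements $\beta_f\in B_f$, $f\in X$, that correspond under all the maps $T_{f,f'}$. Together they give a bijection $\Sigma^0_X\to\Sigma_X$, and we use it to transfer the ordering of $\Sigma^0_X\subset\widetilde\CC$. Any other choice changes all the $\beta_f$ by the same power of $z$. Since $z$ acts on $\Sigma^0_X$ as the deck transformation of $\widetilde\CC$, the resulting ordering is the same. It is coherent, and (1) is clear.

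An element $g\in\Gamma$ lifts to an automorphism of $\widetilde\CC$, and so to an automorphism of $\Sigma^0$. Together with the action of $g$ on $\Sigma$, this gives an automorphism of $B$ covering $g$. It respects every ingredient of the construction, which proves (2).

For (3), let $\eta$ be a small arc around $v$ from $P_i$ to $P_{i+1}$. Then $n_v(\eta)=1=\epsilon_v(f_i,f_{i+1})$. If $u\in\VV$ is different from $v$, then $\eta$ is homotopic rel endpoints in $\OO\setminus\{u\}$ to a path in the leaf through $v$, so $n_u(\eta)=0=\epsilon_u(f_i,f_{i+1})$. Thus $T_{f_i,f_{i+1}}=T_\eta$. The bijection $\Sigma^0_X\to\Sigma_X$ therefore commutes with $\sigma$, and \eqref{eq:alternate} carries over.
\end{proof}

\subsection{Orderings at a singular point}
Let $X_v$ be the set of faces at $v$. The next lemma is the only place where conditions (1) and (2) of Theorem \ref{thm:criterion} are used.

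\begin{lemma}\label{lem:local}
For each $v\in\VV$ there is a $\Gamma_v$-invariant coherent ordering of $\Sigma_{X_v}$ that is standard on each pair of adjacent faces.
\end{lemma}

\begin{proof}
Let $\gamma$ be the singular orbit corresponding to $v$, and put $k=k_v$. Let $E\subset\Sigma_{X_v}$ be the set of outward elements. The monodromy $T^k$ is translation by an integer $m=\pm\psi(m_\gamma)$, and $m\equiv k\pmod 2$ because $T$ exchanges outward and inward elements. Hence on $E$ we have
\[\sigma^k=z^j,\qquad j=(k+m)/2.\]
Condition (1) says exactly that $0<j<k$.

The commuting maps $\sigma$ and $z$ define a transitive action of $\ZZ^2$ on $E$, with point stabiliser generated by $(k,-j)$. So there is a function $t:E\to\RR$ satisfying
\[t(\sigma(s))=t(s)+j/k,\qquad t(z(s))=t(s)+1.\]
A generator $g$ of $\Gamma_v$ commutes with $\sigma$ and $z$, so $t(gs)-t(s)$ is a constant $\tau$.

We claim that $t$ is injective on each $\Gamma_v$-orbit. If $|m|=k-2$, then $j$ is $1$ or $k-1$. It is then coprime to $k$, and $t$ is injective on all of $E$. Otherwise, let $n\geq1$ be least such that $g^n$ preserves the prongs at $v$. Then $g^n$ is represented by $d_\gamma^{\pm1}$, so it acts on each $\Sigma_{f_i}$ as translation by $\pm\psi(d_\gamma)$. Thus $\tau=\pm\psi(d_\gamma)/2n$, which is nonzero by condition (2). This proves the claim.

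Fix a total ordering of the set of orbits $E/\Gamma_v$. Order $E$ first by the value of $t$, and break ties by comparing orbits. By the claim this is a total ordering, and it is $\Gamma_v$-invariant. Since $0<j<k$, it satisfies $s<\sigma(s)<z(s)$ for all $s\in E$.

Extend the ordering to $\Sigma_{X_v}$ by placing the inward element $s+1$ immediately after $s$, for each $s\in E$. The function $t$ is unbounded above and below on the outward elements of each face, so the result is coherent. It satisfies \eqref{eq:alternate}, so it is standard on adjacent faces by Lemma \ref{lem:standard}(3).
\end{proof}

Choose such an ordering for one point in each $\Gamma$-orbit of $\VV$, and transport it to the other points by $\Gamma$. We call these the \emph{local orderings}.

\subsection{The gluing argument}
We combine the standard and local orderings along finite trees.

\begin{lemma}\label{lem:amalgam}
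Let $X_1$ and $X_2$ be sets of faces with $X_1\cap X_2=\{f\}$, such that $X_1\setminus\{f\}$ and $X_2\setminus\{f\}$ lie on opposite sides of $f$. Given coherent orderings of $\Sigma_{X_1}$ and $\Sigma_{X_2}$, exactly one total ordering of $\Sigma_{X_1\cup X_2}$ extends both, and it is coherent.
\end{lemma}

\begin{proof}
Each element outside $\Sigma_f$ lies in a gap $(s,s+1)$ of $\Sigma_f$. Each gap contains elements of only one of $\Sigma_{X_1}$ and $\Sigma_{X_2}$, according to the side to which $s$ points. This gives existence and uniqueness.

For coherence, by symmetry it suffices to consider $h_1\in X_1\setminus\{f\}$, $h_2\in X_2\setminus\{f\}$ and $s_2\in\Sigma_{h_2}$. Let $(s,s+1)$ be the gap of $\Sigma_f$ containing $s_2$. It contains no element of $\Sigma_{h_1}$. Moreover $s_1<s<s_1+1$ for some $s_1\in\Sigma_{h_1}$ pointing towards $f$, and hence towards $h_2$. Therefore $s_1<s_2<s_1+1$.
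\end{proof}

Call a finite set $U\subset\VV$ \emph{saturated} if $i_v(U)$ is short for every $v\in\VV\setminus U$.

\begin{lemma}\label{lem:saturated}
Every finite set $U_0\subset\VV$ is contained in a saturated set.
\end{lemma}

\begin{proof}
We use the following observation. If $u\in\VV$ lies in a sector $A$ at $v$, then $\OO\setminus A$ is connected and misses the leaf through $u$, so it lies in a single sector at $u$.

Let $U_1$ be the set of $v\in\VV\setminus U_0$ for which $i_v(U_0)$ is not short. Such a point $v$ either places two points of $U_0$ in distinct non-adjacent sectors, or places three points of $U_0$ in three different sectors. The first happens for only finitely many $v$, by Lemma \ref{lem:finite} applied to paths joining the corresponding singular leaves. By the observation, the second happens for at most one $v$ per triple. So $U=U_0\cup U_1$ is finite.

Let $v\notin U$ and $u\in U_1$. The sector at $v$ containing $u$ must meet $U_0$, since otherwise $U_0$ would lie in a single sector at $u$. Thus $i_v(U)=i_v(U_0)$, which is short.
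\end{proof}

For a saturated set $U$, put $X_U=\bigcup_{v\in U}X_v$.

\begin{proposition}\label{prop:finiteorder}
If $U$ is saturated, then there is a unique total ordering $<_U$ of $\Sigma_{X_U}$ that restricts to the local ordering of $\Sigma_{X_v}$ for each $v\in U$, and to the standard ordering on each flat pair of faces in $X_U$.
\end{proposition}

\begin{proof}
Place the ends of the faces in $X_U$ on the boundary of a disc in their cyclic order, and draw each face as a chord. The chords are disjoint, so they cut the disc into regions whose dual graph is a finite tree. Write $\partial R$ for the set of faces bounding a region $R$.

For each $v\in U$, one region has $\partial R=X_v$, and we give $\Sigma_{\partial R}$ the local ordering. For any other region, $\partial R$ is flat. Indeed, if $v\in U$ then $R$ lies on the outer side of one face at $v$, so $i_v$ is constant on $\partial R$. If $v\notin U$, then $i_v(\partial R)\subset i_v(U)$ is short. We give these sets $\Sigma_{\partial R}$ their standard orderings.

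Adding one region at a time along the tree, Lemma \ref{lem:amalgam} shows that these orderings have a unique common extension $<_U$. Any ordering as in the statement extends them all, by Lemma \ref{lem:standard}(1), so uniqueness follows.

It remains to show that $<_U$ is standard on an arbitrary flat pair $\{f,f'\}\subset X_U$. Let $f=h_0,h_1,\dots,h_n=f'$ be the edges of the path in the tree from $f$ to $f'$, and let $H$ be the set of these faces. We claim that $H$ is flat. Take $0<l<n$ and $v\in\VV$, and let $A$ be the sector at $v$ with index $i_v(h_l)$. Either $h_l$ is the frontier of $A$, or $h_l$ lies in $A$. In both cases one side of $h_l$ is contained in $A$, and that side contains $f$ or $f'$. So $i_v(h_l)\in\{i_v(f),i_v(f')\}$, which proves the claim.

Consecutive faces $h_l,h_{l+1}$ bound a common region $R$. If $\partial R=X_v$, they are adjacent faces at $v$ because $H$ is flat, and $<_U$ is standard on them by Lemma \ref{lem:local}. Otherwise $<_U$ is standard on them by construction. Thus $<_U$ and the standard ordering of $\Sigma_H$ agree on all consecutive pairs. By repeated use of the uniqueness in Lemma \ref{lem:amalgam}, they agree on $\Sigma_H$, and in particular on $\Sigma_{\{f,f'\}}$.
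\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that $\VV\neq\emptyset$, and let $\Omega$ be the disjoint union of the sets $\Sigma_f$ over all faces. If $U\subset U'$ are saturated, then $<_{U'}$ restricts to $<_U$, by the uniqueness in Proposition \ref{prop:finiteorder}. By Lemma \ref{lem:saturated}, the saturated sets form a directed family with union $\VV$. So the orderings $<_U$ combine to give a total ordering of $\Omega$. Each $g\in\Gamma$ preserves the local and standard orderings, and hence carries $<_U$ to $<_{gU}$. Thus $\Gamma$ preserves the ordering of $\Omega$.

If $\VV=\emptyset$, let $\Omega$ be the disjoint union, over all leaves, of the sets of sections of $\Sigma$ along a leaf. The bundle $B$ from the proof of Lemma \ref{lem:standard} now has a global section, which identifies $\Omega$ with $\widetilde\CC$. As in that proof, the induced ordering is independent of the section and is $\Gamma$-invariant.

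In either case the action on $\Omega$ is nontrivial, since leaf stabilisers are cyclic and $\Gamma$ is not. The theorem follows from D1.
\end{proof}

\section{Computations of detected slopes for knots}\label{sec:knots}

\subsection{Knots whose complements carry flows}
Suppose that the complement of $K\subset S^3$ carries a pseudo-Anosov flow with degeneracy locus $\delta$. Let $\gamma_1,\dots,\gamma_s$ be its singular orbits, and let $k_i$ be the number of prongs of $\gamma_i$. Set
\[L=\sum_{i=1}^s|\mathrm{lk}(K,\gamma_i)|\,(k_i-2)\geq0.\]

\begin{proposition}\label{prop:slopes}
Let $r\in\QQ$.
\begin{enumerate}
\item If $\delta=a\mu+\lambda$ and $|nr+L|<|a-r|$ for some odd integer $n$, then $r\in\LO(K)$.
\item If $\delta=d\mu$ and $|nr+L|<d$ for some even integer $n\neq0$, then $r\in\LO(K)$.
\end{enumerate}
Moreover, $L\equiv d\pmod2$ whenever $\delta=d\mu$.
\end{proposition}

\begin{proof}
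Let $N_0=S^3\setminus(K\cup\gamma_1\cup\dots\cup\gamma_s)$. The group $H_1(N_0)$ is freely generated by $\mu$ and the meridians $m_i$ of the $\gamma_i$. Orient the $m_i$ so that $\lambda=\sum_i|\mathrm{lk}(K,\gamma_i)|\,m_i$.

A loop around a $k$-pronged point reverses the co-orientation exactly when $k$ is odd. So the co-orientation class $\omega$ of $N_0$ satisfies $\omega(m_i)\equiv k_i$, and $\omega(\beta)\equiv\Delta(\beta,\delta)\pmod2$ for each peripheral class $\beta$ of $K$. Define $\psi\in H^1(N_0;\ZZ)$ by
\[\psi(m_i)=k_i-2,\qquad\psi(\mu)=n.\]
In both cases $n\equiv\Delta(\mu,\delta)\pmod 2$, so $\psi$ reduces to $\omega$. Also $\psi(\lambda)=L$, and hence $L\equiv\Delta(\lambda,\delta)\pmod2$. This gives the last assertion.

Write $r=x/y$ in lowest terms with $y>0$. Put $\alpha=x\mu+y\lambda$ and $k=\Delta(\alpha,\delta)$, so that $k=y|a-r|$ in case (1) and $k=yd$ in case (2). The hypothesis says that $|\psi(\alpha)|=y|nr+L|<k$. Since $\psi(\alpha)\equiv k\pmod2$, we obtain $|\psi(\alpha)|\leq k-2$. In particular $k\geq2$. So the flow extends to a pseudo-Anosov flow on $S^3_r(K)$, in which the core has $k$ prongs and meridian $\alpha$.

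The orbits $\gamma_i$ satisfy the conditions of Theorem \ref{thm:criterion}. If $k=2$, then the core is a regular orbit and $\psi(\alpha)=0$. Thus $\psi$ extends over the core, and the theorem applies.

If $k\geq3$, it remains to check that $\psi$ is nonzero on a component of $\delta$. In case (2) its value is $n\neq0$. In case (1) its value is $na+L$. If this were zero, then $|nr+L|=|n|\,|a-r|\geq|a-r|$, contrary to hypothesis.
\end{proof}

\begin{corollary}\label{cor:intervals}
Let $r\in\QQ$.
\begin{enumerate}
\item If $\delta=a\mu+\lambda$ with $a>0$, and $r<a/2$, then $r\in\LO(K)$.
\item If $\delta=d\mu$ and $|r|<\min\{d,(d+L)/2\}$, then $r\in\LO(K)$. This minimum is at least $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $r\neq0$. As $n$ runs through the integers of a fixed parity, the numbers $nr+L$ form an arithmetic progression with difference $2|r|$. This progression meets $(-D,D)$ whenever $|r|<D$. In case (1), the condition $r<a/2$ is equivalent to $|r|<|a-r|$, so Proposition \ref{prop:slopes}(1) applies.

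In case (2), suppose first that $L\geq d$. Since $|r|<d$, some even $n$ satisfies $|nr+L|<d$, and this $n$ cannot be $0$. If instead $L<d$, take $n=\pm2$ with sign opposite to that of $r$. Then $nr+L=L-2|r|$ lies in $(-d,d)$. Finally $d+L$ is positive and even, so the minimum is at least $1$.
\end{proof}

\subsection{Hyperbolic fibered knots}

\begin{proof}[Proof of Theorem \ref{thm:hyperbolic}]
For the suspension flow, $|\mathrm{lk}(K,\gamma_i)|$ is the number of points in which $\gamma_i$ meets the fibre. The Euler--Poincar\'e formula on the capped-off fibre gives $L+(\Delta(\lambda,\delta)-2)=4g-4$. Thus
\[L=4g-2-d\quad\text{if }\delta=d\mu,\qquad L=4g-2-a\quad\text{if }\delta=a\mu+\lambda\text{ with }a>0.\]
Parts (1) and (2) now follow from Corollary \ref{cor:intervals}.

For (3) and (4), take $n=-1$ in Proposition \ref{prop:slopes}(1). We have
\[(L-r)^2-(a-r)^2=4\,(2g-1-a)(2g-1-r).\]
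This is negative when $a\geq2g$ and $r<2g-1$, and also when $a\leq2g-2$ and $r>2g-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lens}]
The lens space slope is an integer $x>0$ \cite{CGLS87}. The knot $K$ is fibered \cite{Ni07} and supports the tight contact structure \cite{Hed10}, so $c(K)=1/a>0$ \cite{HKM07}. A lens space carries no pseudo-Anosov flow, so $|a-x|\leq1$. (These facts are also collected in \cite[Lemma 3.4]{SS26}.)

Greene \cite[Theorem 1.1]{Gre15} shows that $2g\leq x-\sqrt{x}$ if $S^3_x(K)$ is an L-space bounding a smooth negative-definite $4$-manifold with torsion-free first homology. This applies to lens spaces, so $a\geq x-1\geq2g$. The non-L-space slopes are those less than $2g-1$, and they belong to $\LO(K)$ by Theorem \ref{thm:hyperbolic}(3).
\end{proof}

\subsection{Satellite knots}
The following reduction uses familiar gluing arguments; compare \cite{BGHb}.

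\begin{lemma}\label{lem:satellite}
Let $K$ be a satellite knot with companion $J$ and winding number $w$, and let $r\in\QQ\setminus\ZZ$. If $w\neq0$ and $r/w^2\in\LO(J)$, or if $w=0$, then $r\in\LO(K)$.
\end{lemma}

\begin{proof}
Write $S^3_r(K)=M_J\cup V_r$, where $M_J$ is the exterior of $J$ and $V_r$ is the result of surgery on $K$ in the companion solid torus $V$. The group $H_1(V\setminus K)$ is freely generated by $\mu_K$ and $\lambda_J$, and $\mu_J=w\mu_K$ and $\lambda_K=w\lambda_J$ in this group.

Suppose that $w\neq0$, and write $r=x/y$. The assignment $\mu_K\mapsto yw$, $\lambda_J\mapsto-x$ defines a homomorphism $\theta:\pi_1(V_r)\to\ZZ$. Its kernel on $\pi_1(\partial V)$ is generated by a primitive class $\beta$ of slope $r/w^2$. Let $\beta'$ be a class dual to $\beta$, and let $Q=\pi_1(S^3_{r/w^2}(J))$. The left-orderable group $Q$ is normally generated by $\beta'$, so $\beta'$ has infinite order in $Q$. Also $\theta(\beta')\neq0$.

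Van Kampen's theorem now gives a nontrivial homomorphism from $\pi_1(S^3_r(K))$ to the amalgam $Q*_{\ZZ}\ZZ$ that identifies $\beta'$ with $\theta(\beta')$. An amalgam of left-orderable groups along an infinite cyclic subgroup is left-orderable \cite{BG09}. As $S^3_r(K)$ is irreducible, D1 applies.

Suppose that $w=0$. By \cite{Gab89,Sch90}, the manifold $V_r$ is irreducible with incompressible boundary unless $K$ is a closed braid in $V$, or $K$ is a cable and $r$ is its cabling slope. The first is excluded by $w=0$, and the second by $r\notin\ZZ$. So $V_r$ is a knot manifold. Its rational longitude is $\mu_J$, which is order-detected in $V_r$ by D2 and in $M_J$ by \cite[Corollary 1.4]{BGHa}. Now apply D3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibered}]
Let $r$ be rational with $0<|r|<1$. If $K$ is hyperbolic, then $r\in\LO(K)$ by Theorem \ref{thm:hyperbolic}(1) and (2), applied to $K$ or its mirror image, since $a\geq2$. If $K$ is a torus knot, then $r$ is strongly order-detected \cite[Theorem 8.8(1)]{CL}, and $r\in\LO(K)$ by D1.

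Otherwise $K$ is a satellite. A leaf of its JSJ tree gives a companion $J$ that is hyperbolic or a torus knot. Since $K$ is fibered, $J$ is fibered and the winding number $w$ is nonzero \cite{HMS08}. As $|r/w^2|<1$, the previous cases and Lemma \ref{lem:satellite} give $r\in\LO(K)$.

We already know that $0\in\LO(K)$. The statements about detection follow from D2.
\end{proof}

\section{Detected slopes and cabling}\label{sec:cables}

\subsection{Cable knots in \texorpdfstring{$S^3$}{S3}}
To detect every slope on a cable, we need only a small interval of slopes on the companion.

\begin{proposition}\label{prop:cable}
Let $K'$ be the $(p,q)$-cable of a nontrivial knot $K$, with $q\geq2$. Suppose that $r_-<p/q<r_+$, where $r_-,r_+\in\QQ$ are slopes at distance one from each other, and that $(r_-,r_+)\cap\QQ\subset\LO(K)$. Then the conclusions of Theorem \ref{thm:cables} hold for $K'$.
\end{proposition}

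\begin{proof}
By D2, every slope in $[r_-,r_+]$ is order-detected on the exterior $M$ of $K$. Edges of the Farey graph do not cross, so every slope at distance one from $p/q$ lies in $[r_-,r_+]$. The denominators of $r_\pm$ are less than $q$, so $|r_\pm-p/q|>1/q^2$.

Let $r=x/y$ in lowest terms with $y>0$, and put $D=|x-pqy|$. We use Gordon's description of surgery on a cable knot \cite[Section 7]{Gor83}.

If $D=0$, then $S^3_r(K')$ is the connected sum of $S^3_{p/q}(K)$ and a lens space of order $q$. Its group has torsion, so $pq\notin\LO(K')$. However, it has the left-orderable quotient $\pi_1(S^3_{p/q}(K))$, so $pq$ is strongly order-detected.

If $D=1$, then $S^3_r(K')=S^3_{r/q^2}(K)$. Since $|r/q^2-p/q|\leq1/q^2$, we have $r/q^2\in(r_-,r_+)$, and so $r\in\LO(K')$.

If $D\geq2$, then $S^3_r(K')=M\cup X$, where $X$ is Seifert fibered over a disc with two cone points of orders $q$ and $D$. The fibre $h$ has slope $p/q$ on $\partial M$. Write
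\[\pi_1(X)=\langle y_1,y_2,h\mid h\text{ central},\ y_1^{a_1}=h^{b_1},\ y_2^{a_2}=h^{b_2}\rangle,\qquad 0<b_i<a_i,\]
with peripheral subgroup $\langle y_1y_2,h\rangle$. Represent this group in $\widetilde{\mathrm{PSL}}(2,\RR)$ by sending $h$ to translation by $1$, and $y_i$ to an elliptic element with translation number $b_i/a_i$. If the two centres of rotation are far enough apart, then the image of $y_1y_2$ is hyperbolic, and so has an integer translation number $n$. By \cite[Proposition 5.2 and Theorem 1.1]{CL}, the slope of $y_1y_2h^{-n}$ is order-detected in $X$. It is at distance one from $h$, so it is also order-detected in $M$. Hence $r\in\LO(K')$ by D3.

Thus every $r\in\QQ$ is strongly order-detected for $K'$, and every slope is order-detected by D2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cables}]
Take $r_-=\lfloor p/q\rfloor$ and $r_+=r_-+1$. In each case, Theorem \ref{thm:fibered} or Theorem \ref{thm:hyperbolic} shows that $(r_-,r_+)\cap\QQ\subset\LO(K)$. Now apply Proposition \ref{prop:cable}.
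\end{proof}

\subsection{Non-fibered knots and remaining cases}
Fiberedness was used to obtain a flow, to compute $L$, and to exclude $|a|\leq1$. Without it we have the following.

\begin{theorem}\label{thm:general}
Say that a knot has property $(*)$ if its complement carries a pseudo-Anosov flow whose degeneracy locus is not longitudinal. Let $K$ be a nontrivial knot. Suppose that $K$, or some companion of $K$, is a torus knot or has property $(*)$. Then $(-1/2,1/2)\cap\QQ\subset\LO(K)$, and the conclusions of Theorem \ref{thm:cables} hold for every $(p,q)$-cable of $K$ with $|p/q|<1/2$.
\end{theorem}

\begin{proof}
For a knot with property $(*)$, apply Corollary \ref{cor:intervals} to the knot or its mirror image. Torus knots are covered by Theorem \ref{thm:fibered}, and satellites of these knots by Lemma \ref{lem:satellite}. For the cables, apply Proposition \ref{prop:cable} with $(r_-,r_+)$ equal to $(0,1/2)$ or $(-1/2,0)$.
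\end{proof}

\begin{remark}
Gabai and Mosher have announced a construction of pseudo-Anosov flows almost transverse to finite depth foliations. Applied to a foliation containing a minimal genus Seifert surface, it gives property $(*)$ for every hyperbolic knot. Theorem \ref{thm:general} would then apply to all nontrivial knots. Only part of that construction has been written down \cite{Mos96,LT23}, so we have kept $(*)$ as a hypothesis.
\end{remark}

\begin{remark}
A hyperbolic knot with a positive L-space surgery has $c(K)=1/a>0$. If $a\leq2g-2$, then Theorem \ref{thm:hyperbolic}(4) produces L-spaces with left-orderable fundamental groups. So the L-space conjecture predicts that $a\geq2g-1$ for every such knot. We do not know whether $a\geq2g$ always holds. If it does, then the conclusion of Corollary \ref{cor:lens} extends to all hyperbolic L-space knots.
\end{remark}

\end{document}
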